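\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\qf}[1]{\langle #1\rangle}
\newcommand{\pff}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\tH}{\widetilde H}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\ani}{an}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Witt kernels for function fields of quadrics]{Witt kernels and Pfister
neighbors for function fields of quadrics in characteristic $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\phi$ be an anisotropic, possibly singular quadratic form over a field $F$ of characteristic $2$. We prove that if $\dim\phi>2^{n-2}$, then every class in Kato's group $H_2^n(F)$ that dies over $F(\phi)$ is the class of a single Pfister form. This bound is optimal. We deduce the characteristic $2$ case of the Izhboldin--Vishik conjecture on nondegenerate forms with maximal splitting. We also show that $F(\phi)/F$ is excellent for nonsingular forms whose anisotropic part over $F(\phi)$ is small. The proofs use induction on the degree of a purely inseparable extension of exponent $1$.
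\end{abstract}

\maketitle

\section{Introduction}
Fields have characteristic $2$ unless the contrary is stated. In \cite{H}, Hoffmann proved that an extension $K/F$ with $K^2\subseteq F$ is excellent for quadratic forms, and he used this to compute the Witt kernel $W_q(K/F)$. For the function field $F(\phi)$ of a quadric, the Witt kernel is unknown in general and excellence fails. Three problems have guided the work on these extensions.

The first is whether the kernels $H_2^n(F(\phi)/F)$ in Kato's cohomology come from Pfister forms. Aravire and Baeza \cite{AB} computed them for bilinear Pfister forms. For arbitrary $\phi$, answers are known in low degrees, see \cite{KRS}, \cite{IV} in characteristic $\neq2$ and \cite{HS} in characteristic $2$.

The second concerns anisotropic forms of dimension $2^n+x$, $0<x\le 2^n$, whose first Witt index has the largest possible value $x$. Izhboldin and Vishik \cite{IV} conjectured that such a form is a Pfister neighbor if $x>2^{n-2}$. In characteristic $\ne2$, this is known in small dimensions and when $2^n-x\le 7$. It is closely tied to the conjectures of Vishik \cite{Vi} and Karpenko \cite{Ka1} on binary motives. For the role of the latter in characteristic $2$, see \cite{SZ}.

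The third is Kahn's descent problem \cite{Kahn}: is $(q_{F(\phi)})_{\ani}$ defined over $F$ whenever its dimension is less than $\frac12\dim\phi$? The known cases concern anisotropic parts of small fixed dimension, see \cite{Kahn} and, in characteristic $2$, \cite{LM}.

We treat these problems in all dimensions. A form has type $(r,s)$ if it has dimension $2r+s$ and a radical of dimension $s$.

\begin{mainthm}
Let $\phi$ be an anisotropic quadratic form over $F$ of type $(r,s)$ and of dimension at least $2$.
\begin{enumerate}
\item[(i)] If $q$ is a nonsingular form over $F$ with $\dim(q_{F(\phi)})_{\ani}<\frac12(r+s)$, then $(q_{F(\phi)})_{\ani}$ is defined over $F$.
\item[(ii)] If $\dim\phi>2^{n-2}$, then every element of $H_2^n(F(\phi)/F)$ is the class of an $n$-fold quadratic Pfister form.
\end{enumerate}
\end{mainthm}

The bound in (ii) cannot be lowered. We deduce from (ii) a cohomological characterization of Pfister neighbors, and the conjecture of Izhboldin and Vishik for nondegenerate forms in characteristic $2$. Part (i) gives Kahn's bound for totally singular $\phi$, and half of it for nonsingular $\phi$.

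The method is specific to characteristic $2$. Any nonsingular form can be written as $\perp[v_i^2,b_i]$ with the $v_i$ in a finite extension $K/F$ of exponent $1$, and we use induction on $[K:F]=2^m$. The form we are looking for then exists, and is unique, over every field $E$ with $[EK:E]<2^m$. An elementary argument with pencils shows that its Witt class descends to $F$ up to one $(m+1)$-fold Pfister form. This error is removed by means of Milnor operations, for which we rely on the construction of Annala and Elmanto \cite{AE}. The general idea that small objects descend from function fields of large quadrics is also central in \cite{Kahn} and, in terms of Morava motives, in \cite{LS}.

Section 2 collects the results we quote. Section 3 contains the descent theorem and Section 4 the motivic arguments. The Main Theorem is proved in Section 5, and its consequences are drawn in Section 6.

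\section{Terminology and known results}
Our notation follows \cite{EKM} and \cite{H}. Thus $[a,b]$ is the form $ax^2+xy+by^2$, and $\prec$ denotes domination. In $W_q(F)$, the symbol $[a,b]$ is symmetric and biadditive, and $[c^2a,b]=[a,c^2b]$. We call a form \emph{nondegenerate} if it is nonsingular, or the sum of a nonsingular form and some $\qf{c}$ with $c\ne0$.

For anisotropic $\phi$, let $i_1(\phi)$ be the maximal dimension of a totally isotropic subspace of $\phi_{F(\phi)}$, and put $e(\phi)=\dim\phi-i_1(\phi)$. If $\phi$ is nondegenerate, then $i_2(\phi),i_3(\phi),\ldots$ are the further Witt indices in its generic splitting tower. Separable extensions need not be algebraic. They preserve the anisotropy of totally singular forms.

Let $\nu_j$ be the sheaf of logarithmic $j$-forms. By Kato's theorem \cite{K}, we may identify
$$I_q^n(F)/I_q^{n+1}(F)=H_2^n(F)=H^1_{\text{\'et}}(F,\nu_{n-1}).$$
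In the following list, $\phi$ and $\psi$ are anisotropic of dimension at least $2$.

\begin{enumerate}
\item[(F1)] A nonzero anisotropic form in $I_q^n(F)$ has dimension at least $2^n$, and in case of equality it is similar to a Pfister form. Hence $n$-fold Pfister forms with the same class in $H_2^n(F)$ are isometric \cite[\S\S23, 25]{EKM}.
\item[(F2)] If $\psi$ is nonsingular and hyperbolic over $F(\phi)$, then $ab\phi\prec\psi$ for all nonzero values $a$ of $\phi$ and $b$ of $\psi$ \cite[Th.\ 22.5]{EKM}.
\item[(F3)] $H_2^n(F(\phi)/F)=0$ if $\dim\phi>2^n$, or if $\phi$ is totally singular and $\dim\phi>2^{n-1}$. This follows from (F2) and Knebusch's degree conjecture, proved in \cite{AB}. By the latter, a nonzero class becomes the class of an anisotropic Pfister form over some separable extension.
\item[(F4)] If $B$ is an anisotropic $m$-fold bilinear Pfister form and $\rho(v)=B(v,v)$, then $H_2^{m+1}(F(\rho)/F)$ consists of the classes of the forms $B\otimes[1,c]$ \cite{AB}.
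\item[(F5)] $e(\phi)$ is divisible by a power of $2$ that is at least $i_1(\phi)$. In particular, $\dim\phi>2^j$ implies $e(\phi)\ge2^j$ (\cite{P}, \cite{Ka2}).
\item[(F6)] If $\psi_{F(\phi)}$ is isotropic, then $e(\phi)\le e(\psi)$, with equality only if $\phi_{F(\psi)}$ is isotropic (Karpenko--Merkurjev, and Totaro \cite[\S5]{T} for singular forms).
\item[(F7)] If $R$ is a regular local ring of a variety over $F$, or its henselization, then $H^1_{\text{\'et}}(R,\nu_j)$ injects into $H_2^{j+1}$ of the fraction field (\cite{GS} and passage to the limit).
\end{enumerate}

\begin{lem}\label{spec}
Let $\phi$ be anisotropic over $F$ and isotropic over an extension $E$. Then $i_W(q_E)\ge i_W(q_{F(\phi)})$ for every nondegenerate form $q$ over $F$, and $H_2^n(F(\phi)/F)\subseteq H_2^n(E/F)$.
\end{lem}

\begin{proof}
We may assume that $E/F$ is a finite tower of extensions that are separable or quadratic. Passing to the step at which $\phi$ becomes isotropic, we may assume that $E/F$ itself is separable or quadratic. Then the quadric of $\phi$ has a regular point whose residue field embeds in $E$. Indeed, in the separable case an isotropic vector lies outside the radical and gives a smooth point. In the quadratic case some line meets the quadric in the reduced scheme $\Spec E$. The first assertion now follows from the Lang--Nishimura lemma for orthogonal Grassmannians, and the second from (F7).
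\end{proof}

The next lemma is a variant of an argument of Fitzgerald \cite{F}.

\begin{lem}\label{fitz}
Let $\psi$ be nonsingular, anisotropic and hyperbolic over $F(\phi)$. If $\phi_{F(\psi)}$ is anisotropic, then $i_1(\psi)\ge\dim\phi$.
\end{lem}

\begin{proof}
We may assume that $\phi$ represents $1$. Let $U$ and $W$ be the spaces of $\phi$ and $\psi$, and let $x$ be the generic vector of $W$. By (F2) there is a linear injection $f:U_{F(x)}\to W_{F(x)}$ with $\psi(f(u))=\psi(x)\phi(u)$. Let $O$ be the localization of $F[x]$ at the prime $\psi(x)$. Its residue field $\kappa$ is purely transcendental over $F(\psi)$. So $\phi_\kappa$ is anisotropic, and $\psi(f(u))$ has odd valuation for all $u\ne0$. The reduction of $f(U_{F(x)})\cap W_O$ is therefore a totally isotropic subspace of $W_\kappa$ of dimension $\dim\phi$.
\end{proof}

\section{A descent theorem for extensions of exponent one}
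We fix $K=F(\sqrt{a_1},\ldots,\sqrt{a_m})$ with $[K:F]=2^m$ and $m\geq1$. Put $B=\pff{a_1,\ldots,a_m}_b$. The associated totally singular form is $\rho:K\to F$, $v\mapsto v^2$, and $e(\rho)=2^{m-1}$. Apart from completions, extensions of $F$ are finitely generated in this section. We call $E/F$ \emph{bad} if $\rho_E$ is isotropic, that is, if $[EK:E]<2^m$.

Let $V\subseteq K$ be an $F$-subspace with basis $(v_i)$, and let $\ell$ be a nonzero linear form on $V$. For $v\in V_E=V\otimes_FE$ we have $v^2\in E$. We put
$$W_V(E)=\Bigl\{\sum[v_i^2,b_i]\ \Big|\ b_i\in E\Bigr\},\qquad
M_{V,\ell}(E)=E/\{v^2+\ell(v)\mid v\in V_E\}.$$
So $W_V(E)$ is the subgroup of $W_q(E)$ generated by all $[v^2,b]$ with $v\in V_E$. Let $V_0\subset K$ be the hyperplane spanned by the nonempty products of distinct $\sqrt{a_i}$.

\begin{lem}\label{support}
\begin{enumerate}
\item[(i)] Let $V'=\ker\ell$ and $\ell(v_1)=1$. Then $b\mapsto[v_1^2,b]$ induces an isomorphism $M_{V,\ell}(F)\cong W_V(F)/W_{V'}(F)$.
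\item[(ii)] $W_K(F)=W_{V_0}(F)\oplus\{B\otimes[1,c]\mid c\in F\}$.
\item[(iii)] $W_K(F)$ is stable under scaling by $K^{*2}$, and each nonzero anisotropic form in it represents an element of $K^{*2}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Surjectivity is clear. For $v=xv_1+v'$ with $v'\in V'$, we have
$$[v_1^2,v^2+\ell(v)]=[v_1^2,x^2v_1^2+x]+[v'^2,v_1^2].$$
The first summand is isotropic, so the map is well defined. Conversely, suppose that $[v_1^2,b]\perp[v_2^2,b_2]\perp\ldots\perp[v_d^2,b_d]$ is hyperbolic, where $v_2,\ldots,v_d$ is a basis of $V'$. This form dominates the $(d+1)$-dimensional form $v^2+y\ell(v)+by^2$ on $V\oplus F$, which is therefore isotropic. Since $\rho$ is anisotropic, there is a zero with $y=1$.

(ii) We have $B\otimes[1,c]\equiv[1,c]\bmod W_{V_0}(F)$. The sum is direct because anisotropic forms in $W_{V_0}(F)$ have dimension less than $2^{m+1}$.

(iii) The first claim follows from $c[a,b]\cong[ca,b/c]$. For the second, write the given class as $\perp[v_i^2,b_i]$ with $V$ of minimal dimension. View $V$ as a subspace of this form with $V=V^\perp$. An isotropic vector $w$ would lie outside $V$, and then $w^\perp/Fw$ would lie in $W_{V\cap w^\perp}(F)$, contradicting minimality. So the form is anisotropic, and it represents $v_1^2$.
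\end{proof}

Let $\CC$ be a class of separable extensions of $F$. We call $\CC$ \emph{dense} if it has the following two properties.
\begin{itemize}
\item A separable extension of $F$ belongs to $\CC$ if some member of $\CC$ embeds in it over $F$.
\item For each bad $E$, there is a smooth irreducible $F$-variety $Z$ with $Z(E)\ne\emptyset$ and $F(Z)\in\CC$.
\end{itemize}
For a functor $M$, let $M(\CC)$ be the group of families $\xi_E\in M(E)$, $E\in\CC$, that are compatible with all $F$-embeddings.

\begin{thm}\label{descent}
If $\CC$ is dense and $V\neq K$, then the maps $M_{V,\ell}(F)\to M_{V,\ell}(\CC)$ and $W_V(F)\to W_V(\CC)$ are bijective.
\end{thm}

\begin{proof}
Lemma \ref{support}(i) holds over every $E\in\CC$, and forming families is left exact. So the second assertion follows from the first by induction on $\dim V$. We prove the first by induction on the codimension of $V$, for all $F$, $K$, $\CC$ and $\ell$ at once. Write $M=M_{V,\ell}$.

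We use two standard facts. First, if a smooth irreducible variety has a rational point, then each nonempty open subset contains a closed point of odd degree. To see this, move the point by a linear equivalence on a suitable complete curve. Second, the trace of a finite separable extension commutes with maps of the shape $v\mapsto v^2+\ell(v)$.

\emph{Codimension one.} Let $V=\ker g$ for a linear form $g$ on $K$. There is $\lambda\in K\setminus F$ with $\ell(v)=g(\lambda v)$ on $V$. Put $F_1=F(\lambda)$ and $G(v)=g(\lambda v)+\lambda g(v)$. Then $G:K\to F_1$ is $F_1$-linear and surjective, $G^{-1}(F)=V$, and $G|_V=\ell$. For extensions $E'/F_1$, put
$$N(E')=E'/\{v^2+G(v)\mid v\in K\otimes_{F_1}E'\}.$$
If $E/F$ is separable and $E'=E\otimes_FF_1$, then all these $v^2$ lie in $E$. It follows that the inclusion $E\subset E'$ induces an isomorphism $M(E)\cong N(E')$.

The field $F_1$ is bad. Choose $Z$ with $Z(F_1)\ne\emptyset$ and $F(Z)\in\CC$. It is geometrically irreducible, since $F_1/F$ is purely inseparable. Specializing at a general point of odd degree and taking the trace, we see that $N(E')\to N(E'(Z))$ is injective for every $E'/F_1$.

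Let $\xi\in M(\CC)$, and represent $\xi_{F(Z)}$ by a rational function $c$. Then $c(z)=c(z')$ in $N(F_1(Z\times Z))$. Specialize $z'$ to a general point of odd degree and take the trace. This shows that $\xi_{F(Z)}$ comes from an element $c_0\in N(F_1)=M(F)$, which is unique. For any $E\in\CC$, the elements $c_0$ and $\xi_E$ agree over $E(Z)$, hence over $E$.

\emph{Induction step.} Choose $V\subset V^+\subsetneq K$ with $\dim V^+=\dim V+1$. Choose linear forms $\ell_1,\ell_2$ on $V^+$ with $\ell_1|_V=\ell$ and $\ker\ell_2=V$. Over $F(t)$, put
$$f(w)=w^2+\ell_1(w)+t\ell_2(w),\qquad M^+=M_{V^+,\,\ell_1+t\ell_2}.$$

For separable $E/F$, the map $M(E)\to M^+(E(t))$ is injective. Indeed, if $c\in E$ equals $f(w)$, then the pencil
$$\bigl(cy^2+v^2+y\ell_1(v)\bigr)+t\,y\ell_2(v)$$
is isotropic over $E(t)$. By the Amer--Brumer theorem \cite[Th.\ 17.14]{EKM}, its two generators have a common nontrivial zero $(y,v)$ over $E$. As $\rho_E$ is anisotropic, we may take $y=1$. Then $v\in V_E$ and $c=v^2+\ell(v)$.

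The separable extensions of $F(t)$ that lie in $\CC$ form a dense class for $K(t)/F(t)$. The induction hypothesis for $M^+$ therefore shows that $M(F)\to M(\CC)$ is injective. Given $\xi\in M(\CC)$, it also provides $c\in F(t)$ such that, for each $E\in\CC$,
\begin{equation}\label{rel}
c=c_E+f(w),
\end{equation}
where $c_E\in E$ represents $\xi_E$ and $w\in V^+_{E(t)}$. By the injectivity just proved, it suffices to make $c$ constant by adding elements of $f(V^+_{F(t)})$. We first remove the pole of $c$ at an irreducible polynomial $p$, without creating other finite poles. Put $\kappa=F[t]/(p)$.

Suppose that $\kappa$ is not bad. Take any $E\in\CC$ and a prime of $E[t]$ above $p$. It is unramified, and its residue field is separable over $\kappa$, so $\rho$ stays anisotropic there. By \eqref{rel}, $w$ has a pole of some order $j\geq1$ and $c$ has a pole of order exactly $2j$. The leading coefficient of $c$ lies in $\kappa$ and is represented by $\rho|_{V^+}$ over a separable extension of $\kappa$, hence over $\kappa$. Adding $f(v/p^j)$ for a suitable $v\in V^+_{F[t]}$ lowers the order of the pole, and we repeat.

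Suppose that $\kappa$ is bad. Choose $Z$ with $Z(\kappa)\ne\emptyset$ and $E=F(Z)\in\CC$. The function $c_E$ is regular at some point $\bar z\in Z(\kappa')$ with $[\kappa':\kappa]$ odd. Let $O$ be the completion of $F[t]$ at $p$, and let $O'$ be its unramified extension with residue field $\kappa'$. By smoothness, the lifts of $\bar z$ to $Z(O')$ form a polydisc. So $w$ is defined at the generic point of one such lift $z$. Evaluating \eqref{rel} at $z$ and taking the trace gives
$$c=\Tr c_E(z)+f(\Tr w(z)),\qquad \Tr c_E(z)\in O.$$
Let $w_0\in V^+_{F[t,1/p]}$ have the same polar part at $p$ as $\Tr w(z)$. Then $c+f(w_0)$ is regular at $p$.

So we may assume $c\in F[t]$. If $w$ has degree $j\ge2$ in \eqref{rel}, then $c$ has degree $2j$, and we lower this degree as in the first case. Thus we reach $c=c_0+c_1t+c_2t^2$, and $w$ has degree at most $1$ for every $E\in\CC$. Comparing coefficients of $t^2$ shows that $c_2$ vanishes in each $M_{V^+,\ell_2}(E)$. By induction, $c_2=v^2+\ell_2(v)$ for some $v\in V^+$. Adding $f(vt)$ removes the quadratic term. Since $\ell_2\ne0$, adding $f(v')$ for a suitable $v'\in V^+$ then removes the linear term.
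\end{proof}

Fix $q\in W_q(F)$ and $n\ge1$. For an extension $E/F$, we consider two problems. Each asks for a class $\tau\in W_K(E)$ with $\tau\equiv q_E\bmod I_q^{n+1}(E)$, subject to one more condition:
\begin{enumerate}
\item[(A)] $\dim\tau_{\ani}\le k$, where $k<2^n$ is a fixed integer;
\item[(B)] $\tau$ is the class of an $n$-fold Pfister form.
\end{enumerate}
By (F1), each problem has at most one solution over $E$.

\begin{coro}\label{modtop}
If one of these problems is solvable over every bad extension, then there is $\theta\in W_{V_0}(F)$ such that $\theta_{F(\rho)}$ is its solution over $F(\rho)$.
\end{coro}

\begin{proof}
Let $(v_i)$ be the monomial basis of $K$, with $v_0=1$. A solution over $E$ is witnessed by
\begin{itemize}
\item coefficients $b_i$ with $\tau=\sum[v_i^2,b_i]$;
\item the coefficients of a nonsingular form of dimension at most $k$, resp.\ of an $n$-fold Pfister form, with class $\tau$;
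\item the coefficients of scaled $(n+1)$-fold Pfister forms with sum $\tau+q$;
\item two isometries expressing these equalities, after adding hyperbolic planes.
\end{itemize}
The coefficients range over an open subset of an affine space. The scheme of isometries is smooth over it, because orthogonal groups of nonsingular forms are smooth. Hence the solution comes from an $E$-point of a smooth irreducible $F$-variety $Z$ that carries a solution over $F(Z)$.

It follows that the class $\CC$ of separable extensions admitting a solution $\tau_E$ is dense. By uniqueness, the components of the $\tau_E$ in $W_{V_0}(E)$ form a compatible family. By Theorem \ref{descent}, it comes from some $\theta\in W_{V_0}(F)$. Now take the variety $Z$ belonging to $E=F(\rho)$. Over $F(Z)$ we have $\tau=\theta+B\otimes[1,b_0]$. As $Z$ is regular and orthogonal Grassmannians are proper, this equality specializes to the given $F(\rho)$-point. There $B$ is metabolic.
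\end{proof}

\section{Two applications of Milnor operations}
We write $H^{a,b}$ for motivic cohomology with coefficients $\ZZ/2$. Annala and Elmanto \cite{AE} construct bistable operations $P^i$ in characteristic $2$. These satisfy Voevodsky's Adem relations, Cartan formula and instability in all bidegrees, with the constants in $H^{0,1}$ and $H^{1,1}$ equal to zero, and $P^i$ is the square on $H^{2i,i}$. Let $Q_0$ be the Bockstein and $Q_{i+1}=[P^{2^i},Q_i]$. As usual, it follows that the $Q_i$ are commuting derivations of bidegree $(2^{i+1}-1,2^i-1)$.

Let $Y$ be a nonempty smooth $F$-variety and $\check C(Y)$ its \v Cech simplicial scheme. Let $\widetilde C(Y)$ be the cone of $\check C(Y)_+\to(\Spec F)_+$. For a smooth variety $S$, put
$$\tH^{a,b}(S)=\tH^{a,b}\bigl(S_+\wedge\widetilde C(Y)\bigr),\qquad \tH^{a,b}=\tH^{a,b}(\Spec F).$$
Then $H^{a,b}(\check C(Y))=\tH^{a+1,b}$ for $a>b$.

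Let $\mathcal H^{b+1}$ be the Nisnevich sheaf associated with $H^1_{\text{\'et}}(-,\nu_b)$. By Geisser--Levine \cite{GL}, $\ZZ/2(b)=\nu_b[-b]$, and the cone of the map to its \'etale version is $\mathcal H^{b+1}[-b-1]$. Since $\widetilde C(Y)$ is \'etale locally contractible, we get
\begin{equation}\label{BL}
\begin{split}
\tH^{a,b}(S)&=0\quad\text{for } a\le b+1,\\
\tH^{b+2,b}(S)&=\ker\bigl(\mathcal H^{b+1}(S)\to\mathcal H^{b+1}(S\times Y)\bigr).
\end{split}
\end{equation}
In particular, $\tH^{b+2,b}=H_2^{b+1}(F(Y)/F)$ for irreducible $Y$, by (F7).

The following is a version of Voevodsky's vanishing of Margolis homology \cite[\S3]{V} that allows singular quadrics.

\begin{lem}\label{margolis}
Let $\phi$ be anisotropic with $\dim\phi>2^s$, and suppose $Y(E)\ne\emptyset$ whenever $\phi_E$ is isotropic. Then there are operators $T_j$ on $\tH^{*,*}(S)$ of bidegree $(1-2^{j+1},1-2^j)$, natural in $S$, such that
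$$Q_iT_j+T_jQ_i=\delta_{ij}\qquad(0\le i,j\le s).$$
\end{lem}

\begin{proof}
Let $\PP$ be the projective space of $\phi$, let $h$ be its hyperplane class, and let $U$ be the complement of the quadric. Over the quadric, the smooth variety $Y$ has sections Nisnevich locally, so $\widetilde C(Y)$ becomes contractible there. The localization theorem of Morel and Voevodsky \cite{MV} gives
$$\tH^{*,*}(S\times U)=\tH^{*,*}(S\times\PP)=\bigoplus_{0\le l<\dim\phi}h^l\,\tH^{*,*}(S).$$
On $U$, the form $\phi$ trivializes $\mathcal O(2)$. This defines $u\in H^{1,1}(U)$ with $Q_0u=h$. By instability, $Q_iu=h^{2^i}$. Also $Q_ih=0$ for degree reasons. Let $T_jy$ be the coefficient of $h^{2^j}$ in $uy$. Now compare coefficients in $Q_i(uy)=h^{2^i}y+uQ_iy$.
\end{proof}

A smooth quadric $X$ has a \emph{Rost correspondence} if the class $1\times\mathrm{pt}+\mathrm{pt}\times1$ in the Chow group modulo $2$ of $(X\times X)_{\bar F}$ comes from $X\times X$. In characteristic $0$, the next result is due to Izhboldin and Vishik \cite{IV}, following Voevodsky. We adapt their proof.

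\begin{prop}\label{binary}
Let $\psi$ be anisotropic and nondegenerate, and let $s\ge1$. Then $H_2^{s+1}(F(\psi)/F)\ne0$ in each of the following cases.
\begin{enumerate}
\item[(i)] $\dim\psi=2^s+1$ and the quadric of $\psi$ has a Rost correspondence.
\item[(ii)] $e(\psi)=2^s$ and $i_1(\psi)>i_t(\psi)$ for all $t>1$.
\end{enumerate}
\end{prop}

\begin{proof}
In case (ii), the $1$-primordial cycle of \cite[\S73]{EKM} can only meet shell triangles with $i_t\ge i_1$. So it equals $1\times l_{i_1-1}+l_{i_1-1}\times1$, where $l_j$ is the class of a linear subspace of dimension $j$. It restricts to a Rost correspondence on a smooth subquadric of codimension $i_1-1$. This subquadric is isotropic over $F(\psi)$, so Lemma \ref{spec} reduces us to case (i).

Let $Y$ be the quadric, $d=2^s-1$ its dimension, and $\check C=\check C(Y)$. By Rost nilpotence \cite[\S67]{EKM}, the motive of $Y$ has a summand $R$ that becomes $\ZZ/2\oplus\ZZ/2(d)[2d]$ over every residue field of $Y$. As in \cite[Th.\ 4.4]{V}, this gives a triangle $M(\check C)(d)[2d]\to R\to M(\check C)$. Hence there are a class $\mu\in H^{2d+1,d}(\check C)$ and exact sequences
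$$H^{a+2d,b+d}(R)\to H^{a,b}(\check C)\xrightarrow{\ \mu\ }H^{a+2d+1,b+d}(\check C)\to H^{a+2d+1,b+d}(R).$$
We have $H^{i,j}(R)=0$ for $i-j>d$, so multiplication by $\mu$ is bijective for $a>b$. Moreover $\mu\ne0$, since $Y$ has no zero-cycle of odd degree by Springer's theorem.

Let $i\le s$, and let $w\in H^{2^{i+1}-1,2^i-1}(\check C)$ be killed by $Q_0,\ldots,Q_{i-1}$. By Lemma \ref{margolis}, $w=Q_0\cdots Q_{i-1}\gamma$ with
$$\gamma=T_{i-1}\cdots T_0w\in\tH^{i+2,i}=H_2^{i+1}(F(\psi)/F).$$
If $i<s$, then $w=0$ by (F3).

We now show by induction that $Q_i\mu=0$ for $i<s$. Write $Q_i\mu=\mu w$. For $j<i$ we have $\mu Q_jw=Q_jQ_i\mu=0$, so $Q_jw=0$. Hence $w=0$ by the preceding paragraph. Finally, that paragraph with $i=s$ and $w=\mu$ gives a class $\gamma\neq0$.
\end{proof}

In the next statement, $K$, $m$ and $\rho$ are as in Section 3.

\begin{prop}\label{constant}
Put $b=2^{m-1}$. Let $X$ be the quadric of a nondegenerate form $\psi$ with $\dim\psi>2b+2$ and $i_W(\psi_{F(\rho)})>b$. Let $Y$ be the variety of $(b+1)$-dimensional totally isotropic subspaces of $\psi$. Suppose that $\beta\in H_2^{m+1}(F(X))$ dies over $F(X\times Y)$ and that its two images over $F(X\times X)$ agree. Then $\beta$ comes from $H_2^{m+1}(F(\rho)/F)$.
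\end{prop}

\begin{proof}
We first check, by a standard argument, that $\beta$ is unramified. Let $O$ be a local ring of $X$. The quadric $X_O$ has a section. By projection from it, the local ring $R$ of $X_O$ at the generic point of the closed fibre is a localization of $O[t_1,\ldots,t_d]$ at the generic point of its closed fibre. Since $R$ contains the second copy of $F(X)$, the class $\beta_{F(X)(t)}$ comes from $R$. Specializing $t$ to a general point of $F^d$ shows that $\beta$ comes from $O$. By (F7) and \eqref{BL}, we may thus view $\beta$ as an element of $\tH^{m+2,m}(X)$.

Let $\PP\supset X$ be the ambient projective space. We claim that restriction
$$H^{*,b}(\PP\times\check C(Y))\to H^{*,b}(X\times\check C(Y))$$
is bijective. It suffices to prove this with a power $S$ of $Y$ in place of $\check C(Y)$. Over $S$ there is a totally isotropic subbundle $\mathcal E$ of rank $b+1$. The locus $\PP(\mathcal E^\perp)$ has codimension $b+1$ in $\PP\times S$, and it meets $X\times S$ in codimension $b+1$. So removing it does not affect cohomology of weight $b$. Both complements are affine bundles over $\PP(\mathcal E^\vee)$, which proves the claim.

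Put $y=Q_{m-2}\cdots Q_0\beta\in\tH^{2b+1,b}(X)$. As $H^{2b+1,b}(X)=0$, the class $y$ comes from $H^{2b,b}(X\times\check C(Y))$. By the claim, it is the restriction of some $y'\in\tH^{2b+1,b}(\PP)$.

By Lemma \ref{spec}, we may apply Lemma \ref{margolis} with $\phi=\rho$. All $T_j\beta$ vanish by \eqref{BL}, so $T_0\cdots T_{m-2}\,y=\beta$. Hence $\beta$ is the restriction of $T_0\cdots T_{m-2}\,y'\in\tH^{m+2,m}(\PP)$. By the projective bundle formula and \eqref{BL}, this group equals $\tH^{m+2,m}=H_2^{m+1}(F(Y)/F)$. Its elements die over $F(\rho)$, because $Y$ has a point there.
\end{proof}

\section{Witt kernels and excellence for function fields of quadrics}
We keep the notation of Section 3. Let $\varepsilon$ be either the zero-dimensional form or $\qf1$. For a class $\theta$ in a quadratic Witt group, put $|\theta|=\dim(\theta\perp\varepsilon)_{\ani}$. This differs from $\dim\theta_{\ani}$ by at most $1$.

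\begin{prop}\label{key}
Let $\theta\in W_{V_0}(F)$ and $k<2^{m-1}$, and suppose $|\theta_{F(\rho)}|\le k$. Then there is a form $\beta=B\otimes[1,c]$ over $F$, unique up to isometry, with $|\theta+\beta|\le k$.
\end{prop}

\begin{proof}
Uniqueness follows from (F1). For existence, put $\psi=(\theta\perp\varepsilon)_{\ani}$ and $D=\dim\psi<2^{m+1}$. We use induction on $D$, over all base fields. If $D\le k$, take $c=0$. Otherwise $\psi_{F(\rho)}$ is isotropic. The extension $E=F(\psi)$ is separable, so by induction there is a form $\beta$ as required over $E$.

\emph{Case 1: $\beta$ is hyperbolic.} Then $k'=|\theta_E|\le k$ and $e(\psi)=k'+i_1(\psi)$. Since $\rho_E$ is anisotropic, (F6) gives $e(\psi)>2^{m-1}$. By (F5), $e(\psi)$ is divisible by some $2^a\ge i_1(\psi)$. Thus
$$e(\psi)-2^a\le k'<2^{m-1}<e(\psi).$$
So $2^{m-1}$ lies strictly between consecutive multiples of $2^a$, which forces $a\ge m$. As $e(\psi)<D<2^{m+1}$, we get
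$$e(\psi)=2^m,\qquad D=2^{m+1}-k',\qquad i_1(\psi)=2^m-k'>k'.$$

Proposition \ref{binary}(ii) now yields a nonzero class in $H_2^{m+1}(E/F)$. It dies over $F(\rho)$ by Lemma \ref{spec}. By (F4), it is the class of an anisotropic form $\beta_0=B\otimes[1,c]$, which is hyperbolic over $E$ by (F1). The form $\psi$ represents an element of $K^{*2}$: this is clear if $\varepsilon=\qf1$, and otherwise it follows from Lemma \ref{support}(iii). As $\beta_0$ represents all of $K^{*2}$, (F2) gives $\psi\prec\beta_0$. Hence $|\theta+\beta_0|\le2^{m+1}-D=k'$.

\emph{Case 2: $\beta$ is anisotropic.} Over $E$, the form $\psi$ is Witt equivalent to the sum of $\beta$ and a form of dimension at most $k$. Therefore
\begin{equation}\label{big}
|\theta_{E'}|\ge2^{m+1}-k\quad\text{for every $E'/E$ over which $\beta$ is anisotropic.}
\end{equation}
In particular, $D\ge2^{m+1}-k+2$, and
$$i_W(\psi_{F(\rho)})\ge\tfrac12(D-k)>2^m-k>2^{m-1}.$$

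Take $X$ and $Y$ as in Proposition \ref{constant}. Over $F(X\times Y)$ we have $|\theta|<D-2^m<2^m$, so $\beta$ is hyperbolic there by \eqref{big}. The two images of $\beta$ over $F(X\times X)$ agree by uniqueness. So Proposition \ref{constant}, (F4) and (F1) give $\beta\cong(\beta_0)_E$ for some $\beta_0=B\otimes[1,c]$ over $F$.

Put $\psi'=(\theta\perp\beta_0\perp\varepsilon)_{\ani}$. Since $\theta+\beta_0\in W_K(F)$, we have $\dim\psi'\le2^{m+1}+1$. Suppose $\dim\psi'>k$. Then $i=i_W(\psi'_E)\ge\frac12(\dim\psi'-k)$ is positive, and any subspace of $\psi'$ of codimension $i-1$ becomes isotropic over $E$. By \eqref{big} and (F6),
$$2^{m+1}-k<e(\psi)\le\dim\psi'-i\le2^m+\tfrac12(k+1).$$
This contradicts $k<2^{m-1}$. Hence $|\theta+\beta_0|\le k$.
\end{proof}

\begin{thm}\label{step}
Let $m\ge n+1$. If problem {\rm(A)} or {\rm(B)} is solvable over every bad extension, then it is solvable over $F$.
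\end{thm}

\begin{proof}
Take $\theta$ from Corollary \ref{modtop}. For problem (A), let $\varepsilon$ be zero-dimensional. For problem (B), let $\varepsilon=\qf1$ and $k=2^n-1$. In both cases $|\theta_{F(\rho)}|\le k<2^{m-1}$; for (B) this holds because a Pfister form represents $1$.

Proposition \ref{key} gives $\tau=\theta+\beta\in W_K(F)$ with $|\tau|\le k$. The congruence $\tau\equiv q\bmod I_q^{n+1}$ holds over $F(\rho)$. By (F3), applied in degrees $1,\ldots,n$, it holds over $F$. This solves (A).

For (B), the same argument shows $\tau\in I_q^n(F)$, and we have $\dim\tau_{\ani}\le2^n$. By (F1) and Lemma \ref{support}(iii), scaling $\tau$ by an element of $K^{*2}$ gives a Pfister form in $W_K(F)$. Scaling does not change the class modulo $I_q^{n+1}(F)$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Every class in $W_q(F)$ lies in $W_K(F)$ for some finite extension $K/F$ with $K^2\subseteq F$. In both parts we use induction on $m$, where $[K:F]=2^m$, over all base fields. The value $m=0$ is allowed. Note that $W_K(E)=W_{EK}(E)$, and that $[EK:E]<2^m$ if $E$ is bad.

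(i) Put $k=\dim(q_{F(\phi)})_{\ani}$; we may assume $k>0$. The form $\phi$ dominates a totally singular form $\sigma$ of dimension $r+s$. Choose $n$ with $2^n<r+s\le2^{n+1}$, so that $k<2^n$. Enlarge $K$ so that $\sigma=\qf{v_1^2,\ldots,v_{r+s}^2}$ with $v_i\in K$. By Lemma \ref{spec},
\begin{equation}\label{hypA}
\dim(q_E)_{\ani}\le k\quad\text{whenever $\sigma_E$ is isotropic.}
\end{equation}

We claim that (A) is solvable over $F$ for any $q\in W_K(F)$ and any such $\sigma$, isotropic or not, satisfying \eqref{hypA}. These hypotheses pass to extensions. If $\sigma$ is isotropic, take $\tau=q$. Otherwise the $v_i$ are linearly independent, so $m\ge n+1$. The claim then follows from the induction hypothesis and Theorem \ref{step}.

For the solution $\tau$, the class $(q+\tau)_{F(\phi)}$ lies in $I_q^{n+1}$ and has anisotropic dimension at most $2k<2^{n+1}$. So it is zero. Since $\dim\tau_{\ani}\le k$, we get $(q_{F(\phi)})_{\ani}\cong(\tau_{\ani})_{F(\phi)}$.

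(ii) The case $n=1$ is trivial, so let $n\ge2$. Represent the given element by $q\in I_q^n(F)\cap W_K(F)$. By Lemma \ref{spec},
\begin{equation}\label{hypB}
q_E\in I_q^{n+1}(E)\quad\text{whenever $\phi_E$ is isotropic.}
\end{equation}
We claim that (B) is solvable over $F$ for any such $q$ and any $\phi$ of dimension greater than $2^{n-2}$ satisfying \eqref{hypB}. Again the hypotheses pass to extensions. If $\phi$ is isotropic, take $\tau=0$. If $m\ge n+1$, apply the induction hypothesis and Theorem \ref{step}.

For $m\le n$, it suffices to find $\theta\in W_K(F)$ with $\theta\equiv q\bmod I_q^{n+1}(F)$ and $\dim\theta_{\ani}\le2^n$, for then we can scale as above. If $m<n$, take $\theta=q$.

If $m=n$, let $\theta$ be the component of $q$ in $W_{V_0}(F)$. Then $\theta\equiv q\bmod I_q^{n+1}(F)$ and $\dim\theta_{\ani}<2^{n+1}$. By \eqref{hypB} and (F1), $\theta$ is hyperbolic wherever $\phi$ is isotropic. Suppose $\dim\theta_{\ani}>2^n$. The last nonzero form in the generic splitting tower of $\theta$ is similar to a Pfister form, so it has dimension $2^n$. Let $\psi$ be the preceding form, defined over $F'$. Then $\psi$ is hyperbolic over $F'(\phi)$, and $\phi$ is anisotropic over $F'(\psi)$. Lemma \ref{fitz} and $\dim\psi<2^{n+1}$ give
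$$2^{n-2}<i_1(\psi)<2^{n-1}.$$
By (F5), $e(\psi)=2^n+i_1(\psi)$ is divisible by $2^{n-1}$. This is a contradiction.
\end{proof}

\section{Corollaries and remarks}
A form of dimension greater than $2^{n-1}$ is a \emph{Pfister neighbor} of an $n$-fold quadratic Pfister form $\pi$ if it is similar to a form dominated by $\pi$.

\begin{coro}\label{neighbor}
Let $\phi$ be an anisotropic form of any type with $2^{n-1}<\dim\phi\le2^n$, $n\ge1$. The following are equivalent.
\begin{enumerate}
\item[(i)] $\phi$ is a Pfister neighbor.
\item[(ii)] $W_q(F(\phi)/F)\not\subseteq I_q^{n+1}(F)$.
\item[(iii)] $H_2^n(F(\phi)/F)\ne0$.
\end{enumerate}
If these conditions fail, then each element of $W_q(F(\phi)/F)$ is congruent modulo $I_q^{n+2}(F)$ to an $(n+1)$-fold Pfister form in $W_q(F(\phi)/F)$.
\end{coro}

\begin{proof}
The Pfister form of an anisotropic neighbor is anisotropic and lies in the Witt kernel, so (i) implies (ii). By (F3), the Witt kernel is contained in $I_q^n(F)$, so (ii) implies (iii). Given (iii), the Main Theorem and (F1) provide an anisotropic $n$-fold Pfister form that is hyperbolic over $F(\phi)$. Then (F2) gives (i). The last statement is the Main Theorem in degree $n+1$.
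\end{proof}

The following is the characteristic $2$ case of the conjecture in \cite{Ka1}.

\begin{coro}
Let $\phi$ be anisotropic and nondegenerate of dimension $2^n+1$, $n\ge1$. If its quadric has a Rost correspondence, then $\phi$ is a Pfister neighbor.
\end{coro}

\begin{proof}
Combine Proposition \ref{binary}(i) and Corollary \ref{neighbor}.
\end{proof}

We now obtain the conjecture of Izhboldin and Vishik.

\begin{coro}\label{maxsplit}
Let $\phi$ be anisotropic and nondegenerate of dimension $2^n+x$, where $n\ge1$ and $2^{n-2}<x\le2^n$. If $i_1(\phi)=x$, then $\phi$ is a Pfister neighbor.
\end{coro}

\begin{proof}
We have $e(\phi)=2^n$. Each later form in the generic splitting tower has dimension at most $2^n-x<3\cdot2^{n-2}$. Its first Witt index is at most $2^{n-2}$: this is clear if its dimension is at most $2^{n-1}$, and otherwise it follows from (F5). So Proposition \ref{binary}(ii) and Corollary \ref{neighbor} apply.
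\end{proof}

\begin{remark}
The bound in part (ii) of the Main Theorem is optimal for all $n\ge3$. Let $\phi$ be an anisotropic $(n-2)$-fold quadratic Pfister form over $F_0$, and put $F=F_0(x,y,z,w)$. The forms $\pff{x,y}_b\otimes\phi$ and $\pff{z,w}_b\otimes\phi$ are hyperbolic over $F(\phi)$. Their sum has Witt index $2^{n-2}$, so they are not linked. Hence its class in $H_2^n(F)$ is not that of a Pfister form, see \cite[\S24]{EKM}.
\end{remark}

\begin{remark}
Two points remain open here. We obtain Kahn's full bound $\frac12\dim\phi$ only for totally singular $\phi$. Also, Corollary \ref{maxsplit} is proved only for nondegenerate forms, because Proposition \ref{binary} uses the motive of a smooth quadric. By Corollary \ref{neighbor}, extending it to a singular form $\phi$ amounts to finding one nonzero class in $H_2^{n+1}(F(\phi)/F)$.
\end{remark}

\end{document}
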